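\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Remarks}[Theorem]{Remarks}
\numberwithin{equation}{section}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\II}{\operatorname{II}}
\renewcommand{\O}{{\mathcal O}}
\newcommand{\p}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\T}{{\mathcal T}}
\newcommand{\N}{{\mathcal N}}
\newcommand{\V}{{\mathcal V}}
\def\leq{\leqslant}
\def\geq{\geqslant}

\begin{document}

\begin{abstract}
We prove that a projective manifold of dimension at least $10^5$ and dual defect at least two is a scroll or a Grassmannian of lines. In the same range, a quadratic manifold with cyclic Picard group and dual defect one is a hyperplane section of such a Grassmannian. In both cases the Ionescu--Russo conjecture follows, up to finitely many families.
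\end{abstract}

\title{Dual defective manifolds of large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

Let $X\subset\p^N$ be a complex projective manifold of dimension $n$ whose dual variety has codimension $k+1\geq2$. Scrolls give examples with any dual defect $k$, and \cite{BFS} reduces the remaining cases to prime Fano manifolds. The known non-linear ones are the Grassmannians $\G(1,2m)$, with $k=2$, the spinor variety $S^{10}$, with $k=4$, and some of their linear sections. Improving on Ein \cite{Ein}, Ionescu and Russo \cite{IR} proved that $k\leq\frac{n+2}3$ unless $X$ is a scroll. They conjectured that dual defective manifolds with cyclic Picard group are local quadratic entry locus (LQEL) varieties; see also \cite{IR4}. Recently Fedorov \cite{Fe} showed that $X$ is a scroll when $k\geq5$.

We determine the optimal bound in large dimension, together with the extremal case. If $n\geq10^5$ and $X$ is not a scroll, then $k\leq2$, with equality only for $\G(1,2m)$; see Theorem~\ref{main} and Corollary~\ref{bound}. No assumption is made on the equations of $X$ or on its conics. For $k=1$ we obtain the classification when the variety $C$ of lines through a general point is cut out by quadrics, for instance when $X$ is quadratic. We do not settle defect one without this hypothesis, nor the small dimensions.

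The proof runs as follows. Dual defectivity prevents the first two Chern classes of $C$ from both being multiples of powers of the hyperplane class. By a Barth-type theorem for chains of two lines, $C$ then has few secants. The Hodge--Riemann relations bound its degree by a polynomial in $n$, so $C$ contains very many lines and can be identified.

Several ideas are borrowed. Chains of two lines were studied by Hwang and Kebekus \cite{HK}. Proposition~\ref{barth} adapts Deligne's join construction, see \cite{FL}. The identity \eqref{iso} is an infinitesimal form of Ein's self-duality of the normal bundle of a contact locus, and a related Chern character computation appears in \cite{Fe}. The end of the proof for $k=2$ is close to the criterion for being LQEL in \cite{IR4}. The results of \cite{Fe} are not used.

\section{Preliminaries}

\noindent$(*)$ {\it Known results}
\smallskip

We work over $\C$, and $\p(\cdot)$ parametrizes one-dimensional subspaces. A manifold is {\it quadratic} if it is a scheme-theoretic intersection of quadrics. Let $M$ be an embedded projective manifold of dimension $m$, with secant variety $SM$ and secant defect $\delta(M)=2m+1-\dim SM$.

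\begin{enumerate}
\item[(A)] (Barth--Larsen, see \cite{La}) $H^i(M,\Z)\simeq H^i(\p^\infty,\Z)$ for $i<\delta(M)$, via the hyperplane class.
\item[(B)] (Terracini, Fulton--Hansen, Zak, see \cite{Zak}) Two general affine tangent spaces meet in dimension $\delta(M)$. The second fundamental form, contracted with a general tangent vector, has kernel of dimension $\max\{\delta(M)-1,0\}$. If $\delta(M)>m/2$, then $SM$ is the span of $M$.
\item[(C)] (\cite[Theorem 2.1]{IR}, due to Beltrametti--Sommese--Wi\'sniewski, Wi\'sniewski and Hwang) Suppose that the lines of an irreducible covering family through a general point $v$ form a variety $B$ with $\dim B\geq\frac{m-1}2$. Then they span an extremal ray. The general fiber $F$ of its contraction is prime Fano of index $\dim B+2$, and $B\subseteq\p(\mathbf T_vF)$ is smooth, irreducible and non-degenerate.
\item[(D)] (\cite{IR3}) Let $M$ be quadratic. The scheme of lines through a general point is the base scheme of the second fundamental form. If $m$ exceeds twice the codimension, $M$ is a complete intersection.
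\item[(E)] (\cite{IR2}) A linearly normal conic-connected manifold of Picard number at least two is a Segre variety $\p^p\times\p^{p'}$, a hyperplane section of one, or the blow-up of $\p^m$ along a linear space, embedded by the quadrics through the center.
\end{enumerate}

\noindent$(**)$ {\it Setting and notation}
\smallskip

Until Theorem~\ref{main}, $X\subset\p^N$ is a non-linear prime Fano manifold of dimension $n$, with hyperplane class $h$ and dual defect $k\in\{1,2\}$. By \cite{Ein}, $n=2r+k$ and the index is $r+k+1$, for an integer $r$. We assume that
\[r\geq 2\cdot10^4.\]
Fix a general point $x\in X$, let $T=\mathbf T_xX$, and let $\II$ be the second fundamental form at $x$. A hyperplane tangent at $x$ gives a quadric $q\in|\II|$, its Hessian. We write $\II_v=\II(v,\cdot)$, and we use the same letter for a point and a vector over it.

By (C), the lines through $x$ form a smooth irreducible non-degenerate variety $C\subset\p(T)$, of dimension $a=r+k-1$ and codimension $r$. Let $d$ be its degree, $\psi$ its hyperplane class and $C(x)\subset X$ the cone swept out by these lines. Let $\T\subset T\otimes\O_C$ be the bundle of affine tangent spaces, and put
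\[E=(T\otimes\O_C)/\T=N_{C/\p(T)}(-1),\qquad \N=E^*(1).\]
For $\beta\in H^{2j}(C)$ put $\langle\beta\rangle=\int_C\beta\psi^{a-j}$. We call $\beta$ {\it trivial} if it is a multiple of $\psi^j$.

A quadric $q$ containing $C$ gives a section $dq$ of $\N$. Let $Q_v:S^2(\T_v/v)\to E_v$ be the second fundamental form of $C$.

\begin{Lemma}\label{isotropic}
Let $q\supset C$ be a quadric singular at $v\in C$. Then $\T_v$ is isotropic for $q$, and the induced map $\varphi:\T_v/v\to E_v^*$ is the derivative of $dq$ at $v$. Moreover
\begin{equation}\label{syz}
\varphi(b)\big(Q_v(b,b)\big)=0\quad\text{for all }b.
\end{equation}
If $\varphi$ is onto, then $\rk q\geq2r$. If $\rk q=2r$, then $\ker q\subset\T_v$ and $\T_v/\ker q\simeq E_v^*$.
\end{Lemma}
\begin{proof}
Evaluate $q$ on an arc $v+\epsilon b+\cdots$ in the cone over $C$. The terms in $\epsilon^2$ and $\epsilon^3$ give the isotropy and \eqref{syz}. The rest is linear algebra, since $\dim\T_v=r+k$.
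\end{proof}

\noindent$({*}{*}{*})$ {\it Secant lines}
\smallskip

Blow up the diagonal of $C\times C$, with exceptional divisor $G$. Subscripts $1,2$ denote pull-backs from the two factors. The secant lines form a $\p^1$-bundle $\mathcal S=\p(\mathcal U)$ over the blow-up, and $\mathcal U^*$ is spanned, with Chern roots $\psi_1-G$ and $\psi_2$. Let $\zeta$ be the pull-back of the hyperplane class by $\mathcal S\to\p(T)$.

Let $\Sigma_i\subset\mathcal S$ be the preimage of a general $\p^{i-k}$. It is empty or smooth of dimension $i$. Its components are homologous in $\mathcal S$ and pass through general points. Put $N_i=\psi_1^i\cdot\Sigma_i$.

The class $[\Sigma_i]=\zeta^{2a+1-i}$ pushes down to $\sum_p(\psi_1-G)^p\psi_2^{2a-i-p}$, and $(\alpha_2-\alpha_1)G=0$ for every class $\alpha$ on $C$. Hence, for even classes $\alpha,\beta$ with $\alpha\beta\in H^{2i}(C)$ and $i\leq a$,
\begin{equation}\label{secant}
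d\langle\alpha\beta\rangle-\langle\alpha\rangle\langle\beta\rangle=\int_{\Sigma_i}(\alpha_2-\alpha_1)\beta_2 .
\end{equation}

\section{Chains of two lines}

Let $Y\subset X\times X$ be the closure of the union of the products $C(x)\times C(x)$, for $x$ general. It is irreducible. Let $Y'\subset\p^N$ be the closure of the union of the lines $\langle y_1,y_2\rangle$ with $(y_1,y_2)\in Y$, and put
\[f=\dim Y+1-\dim Y'.\]

\begin{Proposition}\label{barth}
Let $\beta\in H^{2j}(X,\Q)$ with $2j<f$. Let $A_1,A_2$ be projective manifolds of dimension $m\geq j$, with maps to $X$ such that $A_1\times A_2$ is sent into $Y$. Then
\[(h^m\cdot A_2)\,\beta|_{A_1}=(\beta h^{m-j}\cdot A_2)\,h^j|_{A_1}.\]
\end{Proposition}
\begin{proof}
Let $J^\circ\subset\p^{2N+1}$ be the $\C^*$-bundle over $Y$ of the points $[y_1:y_2]$ with $y_1,y_2\neq0$. Let $\iota:J^\circ\to J$ be the inclusion in its closure, and let $\Delta\subset J^\circ$ be defined by $y_1=y_2$. Choose $\dim Y'+1$ linear forms with no common zero on $Y'$. Evaluating them on $y_1-y_2$, we cover $J\setminus\Delta$ by $\dim Y'+1$ affine open sets.

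Let $\mathcal I$ be the intersection complex of $J^\circ$, normalized to be $\Q$ on the smooth locus. Then $R\iota_*\mathcal I[\dim J]$ lies in perverse degrees $\geq0$. Artin vanishing and Mayer--Vietoris give $H^i_c(J\setminus\Delta,R\iota_*\mathcal I)=0$ for $i<f$. So $IH^{2j}(J^\circ)\to H^{2j}(\Delta,\mathcal I)$ is injective. As $\beta_1-\beta_2$ vanishes on $\Delta$, it vanishes in $IH^{2j}(J^\circ)$.

The pull-back to any smooth variety factors through intersection cohomology \cite{BB}. Hence $\beta_1-\beta_2$ vanishes on the induced $\C^*$-bundle over $A_1\times A_2$. By the Gysin sequence it is divisible by $h_1-h_2$ on $A_1\times A_2$, so it is killed by $\sum_p h_1^ph_2^{m-p}$. Now push forward to $A_1$.
\end{proof}

For general $v,v'\in C$ put
\[u=r-\rk\II_v,\qquad \sigma=\dim(\im\II_v\cap\im\II_{v'}).\]
We have $u\geq0$ since $\T_v\subset\ker\II_v$. Also $\sigma\geq1$, since $\II(v,v')\neq0$ by the non-degeneracy of $C$. We do not assume that a general line is a contact line, so $u$ may a priori be positive.

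\begin{Lemma}\label{equations}
\begin{enumerate}
\item There are $r-u$ quadrics and $u$ forms of degree at most $u+2$ which vanish on $C$ and generate its ideal along a dense open subset of $C$. On a curve $\Gamma$ meeting this subset, $c_1(E)\cdot\Gamma\leq(r+u^2)\,\psi\cdot\Gamma$.
\item $2f\geq2k+2+2u+\sigma$.
\end{enumerate}
\end{Lemma}
\begin{proof}
(1) Let $l$ be the line with direction $v$. A hyperplane tangent at $x$ gives a section of $N^*_{l/X}(1)=\O^a\oplus\O(1)^r$. This section vanishes doubly at $x$, hence identically, exactly when $q(v,\cdot)=0$. So the hyperplane is tangent along $l$ if and only if it annihilates $\im\II_v$. It follows that the spanned bundle $N_{X/\p^N}(-1)|_l$, of degree $r$, has $r-u$ non-trivial summands. Each of them has degree at most $u+1$.

Write $X$ near $x$ as the graph of $F_2+F_3+\cdots$ over $T$. All the $F_p$ vanish on $C$. A vector $y\in T$ gives a section of $N_{X/\p^N}(-1)|_l$, equal at the point $\epsilon v$ to $-\sum\epsilon^{p-1}dF_p(v)y$. It is zero exactly when $y\in\T_v$, because the $F_p$ define the smooth scheme of lines through $x$. A non-zero section vanishes to order at most $u+1$, so $\T_v=\bigcap_{p\leq u+2}\ker dF_p(v)$. This gives the required forms. The exterior product of their differentials gives the inequality.

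(2) By the first paragraph and Terracini's Lemma, $\dim Y'\leq n+2(r-u)-\sigma$. Thus
\[f\geq\dim Y+1-n-2(r-u)+\sigma.\]
The triples $(x,y_1,y_2)$ form a family of dimension $2n+k$. Fix a general $(y_1,y_2)\in Y$ and a general $p\in\langle y_1,y_2\rangle$. For each middle point $x$, the lines through $p$ in the plane $\langle x,y_1,y_2\rangle$ cut a one-parameter family of pairs on $\langle x,y_1\rangle\cup\langle x,y_2\rangle$. These pairs lie in $Y$, and a general one determines $x$. Hence $f\geq2n+k-\dim Y+1$. Add the two inequalities.
\end{proof}

Embed $C$ in $X$ as a hyperplane section of $C(x)$. On each line through $x$, the bundle $T_X$ splits as $\O(2)\oplus\O(1)^a\oplus\O^r$. The corresponding filtration at $x$ is $v\subset\T_v\subset T$. Therefore, in $K(C)$,
\begin{equation}\label{restriction}
T_X|_C=(n+1)\O(1)-\O+E-E(1).
\end{equation}

\begin{Proposition}\label{few}
Assume that $c_1(E)$ or $c_2(E)$ is non-trivial. Then $\delta(C)\leq4$, $u\leq3$, and $N_i\leq r^8$ for $i\leq6$.
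\end{Proposition}
\begin{proof}
The first bound is (A). If $f\geq7$, Proposition~\ref{barth} with $A_1=A_2=C$ shows that $\ch_2(T_X)|_C$ and $\ch_3(T_X)|_C$ are trivial. By \eqref{restriction} and Hard Lefschetz, so are $c_1(E)$ and $\ch_2(E)$. Hence $f\leq6$, which gives $2u+\sigma\leq8$ and $u\leq3$. By (B), for general vectors $v,v'$ over $C$,
\[\dim\ker\II_{v+v'}\leq\dim(\ker\II_v\cap\ker\II_{v'})+\sigma\leq\delta(C)+2u+\sigma\leq12.\]

Let $\lambda=i-k\leq5$; we may assume $\lambda\geq0$. The number $N_i$ counts the triples $(v,v',p)$ with $p\in\langle v,v'\rangle\cap\p^\lambda$ and with $v$ on $i$ general hyperplanes. These are general points of $\mathcal S$. Write $v=p+z$ and $v'=p-z$, with $(p,z)\in\mathbb A^\lambda\times T\subset\p^\lambda\times\p^n$. Then $\II(p,z)=0$.

These bilinear equations cut a linear section of the Segre variety. Its components have total degree at most $\binom{n+\lambda}{\lambda}$, and those through our points have dimension at most $\lambda+12$. On them our points are isolated solutions of equations of degree at most $5$, by Lemma~\ref{equations}. The refined B\'ezout Theorem \cite[12.3]{Fu} gives $N_i\leq5^{17}\binom{n+5}5\leq r^8$.
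\end{proof}

\section{Chern classes of the variety of lines}

Let $I\subset X\times X^*$ be the conormal variety and $\xi$ the hyperplane class of $X^*$. Put $n^*=\dim X^*$, so that $\xi^{n^*+1}=0$ and $h^k\xi^{n^*}>0$. Let $I_j\subset I$ be the preimage of a general $j$-dimensional linear section of $X^*$. Let $I^\circ\subset I$ be the union of the $k$-dimensional fibers of $I\to X^*$.

\begin{Lemma}\label{hessian}
The Hessian has rank $2r$ at every point of $I^\circ$. Moreover $I_2\subset I^\circ$, and $I\setminus I^\circ$ has codimension at least two.
\end{Lemma}
\begin{proof}
The kernel of the Hessian is the kernel of the differential of $I\to X^*$, so the generic rank is $2r$. Let $H$ be a general hyperplane tangent at $x$, and let $X_0$ be a general linear section of $X$ of dimension $2r$. Then $X_0\cap H$ has a single node. It contains the $r$-dimensional manifold $C(x)\cap X_0$, which passes through the node.

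In suitable local coordinates these two varieties are $\sum x_iy_i=0$ and $y=0$. So the vanishing cycle is homologous to the link of the node in $C(x)\cap X_0$, which bounds the rest of that manifold. The vanishing cycles are all conjugate, so the smooth hyperplane sections of $X_0$ have no vanishing homology. The same then holds for every smooth $X_0$.

Now let $(y,H)\in I^\circ$ and take $X_0$ general through $y$. Then $X_0\cap H$ has isolated singularities. An isolated hypersurface singularity other than a node has two vanishing cycles with intersection number $\pm1$. So $y$ is a node, and the Hessian has rank $2r$.

The locus in $X^*$ with larger fibers has codimension at least two, so $I_1\subset I^\circ$. Since $h,\xi$ generate $\Pic I$ and are independent on $I_1$, there is no divisor in $I\setminus I^\circ$. Hence that locus has codimension at least three, and $I_2\subset I^\circ$.
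\end{proof}

Consider a linear system $\p^j$ of hyperplanes tangent at $x$, contained in $I^\circ$. By the lemma, a general pencil is such a system. The kernels of the Hessians form a bundle $K$ of rank $k$, with an exact sequence
\[0\to K\to T\otimes\O\to T^*\otimes\O(1)\to K^*(1)\to0.\]
Thus $c_1(K)=-r\xi$. The kernels are limits of tangent spaces to contact loci, so $\p(K)$ maps to $C$. By Lemma~\ref{isotropic}, it is the transversal zero locus of a section of $\N\boxtimes\O(1)$ on $C\times\p^j$, and on it
\begin{equation}\label{iso}
\T/K\simeq E^*\otimes\O(\xi).
\end{equation}
For $j=1$ the exact sequence shows that $T^*\to H^0(K^*)$ is onto, so the image of $\p(K)$ spans a $\p^a$. We also get $c_r(\N)\psi^{k-1}=1$ and $c_{r-1}(\N)\psi^k=r$. The self-intersection formula $c_r(\N^*(2))=d\psi^r$ now gives
\begin{equation}\label{cong}
(-1)^rd^2=1-2r+4\,\psi^2\cdot(\text{an integral class}).
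\end{equation}
In particular, $d$ is odd.

\begin{Proposition}\label{nontrivial}
Assume that $k=2$, or that $k=1$ and $C$ is quadratic. Then $c_1(E)$ or $c_2(E)$ is non-trivial.
\end{Proposition}
\begin{proof}
Suppose that $c_1(E)=e\psi$ and $2\ch_2(E)=\tau\psi^2$, so that $c_2(E)=\frac12(e^2-\tau)\psi^2$. We have $e>0$, because $C$ is not linear. Let $D$ be the largest integer dividing $\psi^2$ in $H^4(C,\Z)$ modulo torsion. Then $\frac D2(e^2-\tau)\in\Z$ and $D\mid d$. By \eqref{cong}, $D\mid 2r-1$.

We shall use a parity remark. Suppose that $q\supset C$ is singular along a line $\p(U)\subset C$, and that $\T_v\cap\ker q=U$ for all $v\in\p(U)$. On this line, $\T/U$ is a maximal isotropic subbundle of $T/\ker q$, of degree $-e$. The Pl\"ucker class of a spinor variety is divisible by two, so $e$ is even.

\smallskip
{\it Case $k=2$.} On the surface $\p(K)$ given by a pencil, $\psi^2=r$ and $\psi\xi=1$. So $D\mid r$, and $D=1$. Taking $\ch_2$ in \eqref{iso} gives $\tau r=e$. The remark applies to the fibers of $\p(K)$, so $e$ is even, and then $\tau$ is an even integer. Thus $e\geq2r$, and Lemma~\ref{equations} gives $u\geq2$ and $f\geq5$.

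We claim that every algebraic class $\gamma\in H^4(X,\Q)$ is a multiple of $h^2$. Subtracting such a multiple, we may assume that $\gamma$ vanishes on a general contact plane. Let $\mathcal F$ be the irreducible projective covering family of lines on $X$. Let $\varepsilon\in\Pic(\mathcal F)\otimes\Q$ be obtained by integrating $\gamma$ along the lines. Choose a smooth modification $X'\to X$ over which the varieties of lines through general points extend to a family of $a$-dimensional cycles $C_s\subset\mathcal F$, $s\in X'$. Let $U'\to X'$ be its normalized total space.

The product of the cones over two curves of $C_s$ lies in $Y$. By Proposition~\ref{barth}, the ratio $\varepsilon\cdot\Gamma/\deg\Gamma$ is the same for all curves $\Gamma\subset C_s$. By specialization it does not depend on $s$, so it is zero. Now $H^1(C,\Q)=0$ by (A), and $U'\to X'$ is equidimensional. By Zariski's Lemma, $\varepsilon$ is therefore the pull-back to $U'$ of a $\Q$-divisor $\theta$ on $X'$.

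Let $\Gamma\subset X'$ be a curve contracted in $X$, and fix $s_0\in\Gamma$. The cycles $C_s$, $s\in\Gamma$, lie in one $\p^{n-1}$, so they all meet $C_{s_0}$. Hence some curve of $U'$ dominates $\Gamma$ and has image in $C_{s_0}$. This gives $\theta\cdot\Gamma=0$. So $\theta$ comes from $X$ and is a multiple of $h$. As $\varepsilon$ comes from $\mathcal F$, this multiple is zero, and $\varepsilon$ is numerically trivial.

On the variety of pairs of points on a line we have $\gamma_1-\gamma_2=(h_1-h_2)\varepsilon$. Since $X$ has Picard number one, it is connected by chains of lines from $\mathcal F$. On a smooth projective variety of such chains dominating $X\times X$, the class $\gamma\otimes1-1\otimes\gamma$ thus vanishes. Hence $\gamma=0$, as claimed.

So the algebraic classes in $H^4(I,\Q)$ are combinations of $h^2,h\xi,\xi^2$. These are independent on $I_2$, hence $I\setminus I^\circ$ has codimension at least three. Therefore \eqref{iso} holds over a general net. Put $c_2(K)=\nu\xi^2$ there, so that $\psi^2=r\psi\xi-\nu\xi^2$ on $\p(K)$. Taking $\ch_2$ gives $\tau\psi^2=e\psi\xi+(\nu-\binom{r+1}2)\xi^2$. Since $\tau\geq2$, we obtain
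\[\nu=\frac{r(r+1)}{2(\tau+1)}<\frac{r^2}4.\]

The contact planes define a rank three subbundle $\V$ of $\C^{N+1}\otimes\O$ on $I^\circ$. It restricts to $\O\oplus K$ on the net, and its map to the Grassmannian contracts $I_1$ to a curve. Hence $c_1(\V)=-r\xi$ and $c_2(\V)=\nu\xi^2$. The kernel of a general linear form $\ell$ on $\V$ extends to a reflexive sheaf $\V'$ of rank two on $I$, with the same $c_1$ and $c_2$.

By Bogomolov's inequality \cite[7.3]{HL}, $\V'$ has a saturated line subsheaf $\O(-p'h-p\xi)$ which destabilizes it for some polarization. Here $p'\geq0$, since $\V'$ is trivial on a general contact plane. Put $A=-2p'h+(r-2p)\xi$. Then $A^2-(r^2-4\nu)\xi^2$ is effective or zero. By the Hodge Index Theorem, $A\cdot\omega^{n^*+1}$ never vanishes for $\omega$ ample, so it is always positive. Taking $\omega=\xi+\epsilon h$ with $\epsilon$ small gives $p'=0$, and then $p<r/2$.

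The subsheaf thus selects one point in each general contact plane. On the divisor $\{\ell=0\}\subset I$, its exterior product with $\O(-h)\subset\V'$ is a non-zero section of $\O(h+(p-r)\xi)$. This is impossible, as that bundle is negative on the fibers of $I\to X$.

\smallskip
{\it Case $k=1$.} Now $\N$ is spanned by the system $\mathcal Q$ of all quadrics through $C$. The pairs $(v,q)$ with $q\in\mathcal Q$ singular at $v\in C$ form a projective bundle over $C$. It maps birationally to $\mathcal Q$, because $c_r(\N)=1$. For $1\leq j\leq3$, let $Z_j\subset C\times\p^j$ be the preimage of a general $\p^j\subset\mathcal Q$, and put $m_j=\psi^j\cdot Z_j$. Then $Z_j$ is smooth and rational, and adjunction gives
\[c_1(Z_j)=\psi+(j+1-r)\xi,\qquad c_2(Z_j)=\tau\psi^2+(j+1-e)\psi\xi+\tbinom{r-j}2\xi^2.\]
The equalities $\chi(\O_{Z_j})=1$ for $j=1,2,3$ become
\begin{equation}\label{m}
m_1=r,\qquad(1+\tau)m_2=\tbinom r2+er,\qquad\tau(rm_2-m_3)=e(r^2-m_2).
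\end{equation}

The class $-K_{Z_2}$ is relatively ample over $\p^2$. So $Z_2$ is the blow-up of $9-K^2_{Z_2}=r^2-m_2$ distinct points, and its exceptional curves map to lines of $C$. There is at least one such point. Otherwise Lemma~\ref{isotropic} would give a net of quadrics of constant rank $2r$ in $2r+1$ variables, whereas such a system is at most a pencil by \cite[Theorem 2.16]{IL}. Along an exceptional curve, the kernel $(\T_v\cap\ker q)/v$ of the differential of $Z_2\to\p^2$ has dimension one. By the parity remark, $e$ is even.

Four general sections of $\N$ have rank at least three everywhere, since $2(r-2)>r$. So $\psi$ is ample on $Z_3$, while $\xi$ is not. The Hodge Index Theorem gives $rm_3<m_2^2$. By the last equation of \eqref{m}, $0<\tau<er/m_2$, and by the middle one $m_2>\binom r2$. Also $e\leq r-1$, since $\N$ is spanned and non-trivial. Hence $0<\tau<2$. So $\frac12(e^2-\tau)$ is not an integer. As $D$ is odd, we get $D\geq3$ and $\tau\notin\Z$.

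By \eqref{syz} for a general $q\in\mathcal Q$, the $r$ quadrics of $Q_v$ are not a regular sequence. By (D), the lines through a general $v\in C$ thus form a non-empty variety $B\subset\p^{r-1}$ cut out by quadrics. Since $-K_C=(r+1-e)\psi$, it has codimension $e$. The hyperplane class of $B$ is obtained by integrating $\psi^2$ along the lines, so it is divisible by $D$ modulo torsion. Therefore $3^{r-1-e}\leq\deg B\leq2^e$, and
\begin{equation}\label{large}
e\geq\tfrac35(r-1).
\end{equation}

On the other hand, $c_r(E)\equiv\pm(1-r)\not\equiv0$ modulo $D$, so $SC=\p(T)$. By \eqref{restriction}, $c_3(T_X)|_C\in2c_2(E)\psi+\Z\psi^3$. This is not an integral multiple of $\psi^3$, so $\delta(X)\leq6$ by (A). Let $p\in T$ be general. Off $G$, the curve $\Sigma_1$ consists of the $z\in\ker\II_p$ with $p\pm z\in C$. By (B), it is cut out by quadrics in a space of dimension at most $5$. So $N_1\leq32$, and $\deg K_{\Sigma_1}\leq29N_1$ by the genus bound for plane curves.

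On $\Sigma_1$ the classes $\psi_1,\psi_2,G$ all have degree $N_1$, since $\mathcal U=\O\oplus\O(-\psi_1)$ there. Adjunction in $\mathcal S$ gives $\deg K_{\Sigma_1}=(2e-r-2)N_1$. Thus $2e\leq r+31$, contradicting \eqref{large}.
\end{proof}

\section{The degree of the variety of lines}

The next lemma bounds the restriction of a primitive class to a subvariety, independently of $d$.

\begin{Lemma}\label{CS}
Let $Z\to C$ be a map from a projective manifold of dimension $j\leq2$, with $g=\psi^j\cdot Z>0$. Let $\eta$ and $\beta$ be real classes on $C$ of types $(1,1)$ and $(2,2)$, with $\langle\eta\rangle=\langle\beta\rangle=0$. Put $|\eta|^2=-\langle\eta^2\rangle$ and $c_i=c_i(E)$.
\begin{enumerate}
\item If $j=1$, then $(\eta\cdot Z)^2\leq g\,|\eta|^2\,(c_1\cdot Z)$.
\item If $j=2$, then $-\eta^2\cdot Z\leq2g|\eta|^2+(\eta\psi\cdot Z)^2/g$.
\item If $h^{1,1}(C)=1$ and $Z$ is a rational surface whose image spans at least a $\p^{a-2}$, then $(\beta\cdot Z)^2\leq g\,\langle\beta^2\rangle\,(c_1^2-c_2-c_1\psi+\psi^2)\cdot Z$.
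\end{enumerate}
\end{Lemma}
\begin{proof}
On $C\times Z$, the classes $\psi,\eta,\beta$ come from $C$, and $H$ is the hyperplane class of $Z$.

For (1) and (3), take a general linear map $\pi:T\to\C^{a-j+1}$. It defines a morphism $Z\to\p^{a-j}$. Let $R$ be the pull-back of the universal quotient bundle. The condition $\pi(v)\in\C\pi(z)$ defines the zero locus $V\subset C\times Z$ of a section of $\O(1)\boxtimes R$. It contains the graph, which we still call $Z$.

Off the graph, $V$ is smooth of dimension $2j$ by Bertini's Theorem. It is also smooth along the graph, because $\pi|_{\T_v}$ fails to be onto only in codimension $j+1$. We have
\[[V]=\sum_p\psi^{a-j-p}H^p,\qquad N_{Z/V}=\ker(\pi|_\T)\otimes\O(1).\]
Put $z=[Z]-\psi^j/d$. Then $z\cdot\psi^j=0$ and $z^2=c_j(N_{Z/V})-g/d$.

The bundle $\O(1)\boxtimes R$ is spanned and $1$-ample; for $j=2$ this holds because the image of $Z$ in $\p^{a-2}$ is non-degenerate. By Sommese's Lefschetz Theorem \cite{So}, $H^i(V)\simeq H^i(C\times Z)$ for $i<2j-1$. In particular $V$ is connected.

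If $j=1$, then $\eta$ and $z$ are orthogonal to $\psi$, with $-\eta^2=g|\eta|^2$ and $-z^2=c_1\cdot Z-g+g/d$. The Hodge Index Theorem gives (1).

If $j=2$, then $H^{1,1}(V)$ is spanned by $\psi$ and $H^{1,1}(Z)$. The formula for $[V]$ shows that $\beta$ and $z$ are orthogonal to every product of two such classes, so they are primitive. The intersection form is positive definite on real primitive $(2,2)$-classes, and $\beta^2=g\langle\beta^2\rangle$. The Cauchy--Schwarz inequality gives (3).

For (2), blow up the graph in $C\times Z$ and form the bundle of secant lines as in $({*}{*}{*})$. The classes $\zeta$ and $P=\psi+H-G$ are nef. The push-forwards of $\zeta^a$ and $G\zeta^a$ to $C\times Z$ are $\sum_p\psi^{a-1-p}H^p$ and the class of the graph. So the products of $\eta^2$, $\eta\psi$ and $\psi^2$ with $P\zeta^a$ are
\[-2g|\eta|^2-\eta^2\cdot Z,\qquad-\eta\psi\cdot Z,\qquad(2d-1)g.\]
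Apply the Hodge Index Theorem.
\end{proof}

\begin{Proposition}\label{degree}
Under the assumptions of Proposition~\ref{nontrivial}, $d\leq r^{63}$.
\end{Proposition}
\begin{proof}
Proposition~\ref{few} applies. In particular $c_1(E)\cdot\Gamma\leq2r\,\psi\cdot\Gamma$ for curves $\Gamma$ through a general point.

Suppose first that $h^{1,1}(C)\geq2$, and take $\eta\neq0$ as in the lemma. By \eqref{secant} and symmetry,
\[2d|\eta|^2=-(\eta_1-\eta_2)^2\cdot\Sigma_2,\qquad \psi_1^2\cdot\Sigma_2=\psi_1\psi_2\cdot\Sigma_2=\psi_2^2\cdot\Sigma_2.\]
So $\Sigma_2$ is not empty. On each component $Z$, the classes $\psi_1$ and $\psi_2$ are numerically equal, with square $g>0$. For a real $(1,1)$-class $\alpha$ on $Z$, the formula $\|\alpha\|^2=(\alpha\psi_1)^2/g-\alpha^2$ defines a seminorm. Apply (2) to both projections of $Z$, and (1) to their general hyperplane sections. This gives $\|\eta_i\|^2\leq(4r+2)g|\eta|^2$. Summing over the components, we get
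\[2d|\eta|^2\leq\sum_Z\|\eta_1-\eta_2\|^2\leq4(4r+2)N_2|\eta|^2,\]
so $d\leq r^{10}$.

Suppose now that $h^{1,1}(C)=1$. Then $c_1(E)=e\psi$ with $1\leq e\leq2r$, and $c_2(E)$ is non-trivial. Let $Z$ be the surface $\p(K)$ over a general pencil if $k=2$, and the surface $Z_2$ if $k=1$. It is rational and $g\leq r^2$. Its image spans at least a $\p^a$, as it contains the kernels of a pencil of constant rank $2r$. Put
\[\alpha=g\,c_2(E)-(c_2(E)\cdot Z)\psi^2,\qquad b_p=\langle\alpha^p\rangle\in\Z.\]
Then $\alpha\cdot Z=0$.

Since $E$ is spanned, $c_2(E)$ and $e^2\psi^2-c_2(E)$ are represented by effective cycles on every subvariety. So in an intersection number on $\Sigma_i$, replacing a factor $\psi^2$ by $\alpha$ multiplies the bound $N_i$ by at most $8r^4$. Now \eqref{secant} gives
\[0<\Delta:=db_2-b_1^2\leq r^{17},\qquad|db_3-b_1b_2|\leq r^{21}.\]
Here $\Delta>0$ by the Hodge--Riemann relations, because $\beta=\alpha-(b_1/d)\psi^2$ is primitive and non-zero, and $\langle\beta^2\rangle=\Delta/d$.

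Since $\beta\cdot Z=-b_1g/d$, part (3) of the lemma gives $b_1^2\leq4r^2\Delta d\leq r^{20}d$. Hence $1\leq b_2\leq r^{21}$. If $b_3\neq0$, then $d\leq r^{21}+r^{31}\sqrt d$. If $b_3=0$, then $|b_1|\leq r^{21}$ and $d\leq r^{17}+r^{42}$. In both cases $d\leq r^{63}$.
\end{proof}

\begin{Corollary}\label{lines}
Under the same assumptions, there is a covering family of lines on $C$ whose members through a general point $v$ form a variety $B\subset\p^{a-1}$ of codimension $t\leq r/20$.
\end{Corollary}
\begin{proof}
Let $t_0$ be the height of the ideal generated by the quadrics of $Q_v$. Choose $t_0$ hyperplanes tangent at $v$ and $a-t_0$ hyperplanes through $v$ whose initial forms are a regular sequence. They meet $C$ at $v$ in an isolated point of multiplicity $2^{t_0}$. So $t_0\leq\log_2d$.

A line in a base direction of $Q_v$ has contact of order at least three with $C$. It therefore lies on the quadrics of Lemma~\ref{equations}. Each of the other $u\leq3$ equations imposes at most three further conditions. So we may take $t\leq63\log_2r+9\leq r/20$.
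\end{proof}

\section{Dual defective manifolds versus Grassmannians}

\begin{Theorem}\label{main}
Let $X\subset\p^N$ be a non-linear prime Fano manifold of dimension $n$ and dual defect $k>0$, with $n-k\geq4\cdot10^4$. Up to isomorphic projection, the following hold.
\begin{enumerate}
\item If $k\geq2$, then $k=2$ and $X$ is $\G(1,2m)$ in its Pl\"ucker embedding.
\item If $k=1$ and the variety of lines through a general point is quadratic, then $X$ is a hyperplane section of $\G(1,2m)$. In particular, this holds if $k=1$ and $X$ is quadratic.
\end{enumerate}
\end{Theorem}
\begin{proof}
Assume first that $k\leq2$. Let $\phi:C\to W$ be the contraction given by Corollary~\ref{lines} and (C). Let $F$ be the fiber through a general point $v$, and put $w=\dim W$. Then $B\subseteq\p(\mathbf T_vF)$ has codimension $t'=t-w\geq0$.

Suppose that $w=0$. By (B), $SB=\p^{a-1}$, so a general tangent vector at $v$ is $b+b'$ with $b,b'\in B$. The map $Q_v(b+b',\cdot)$ kills the intersection of the affine tangent spaces to $B$ at $b$ and $b'$. This intersection has dimension at least $a-2t$, which contradicts (B) and $\delta(C)\leq4$. Thus $w\geq1$.

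\smallskip
{\it Case $k=2$.} If $c_1(E)$ were trivial, $C$ would be Fano with $-K_C=(a+1-t)\psi$. It would then have Picard number one by \cite{Wi}, which is not the case. So by \eqref{restriction} the class $\ch_2(T_X)$ is not a multiple of $h^2$. Now (A) gives $\delta(X)\leq4$ and $\delta(C)\leq2$. In particular $SC=\p(T)$ and $\delta(C)=2$.

Let $p\in\p(T)$ be general. If $p\pm z\in C$, then $\II(p,z)=0$. So the three-dimensional cone of secants through $p$ lies in $\p(\ker\II_p+\C p)$. By (B) this space has dimension at most three, so it equals the cone. The entry locus lies on a quadric of $|\II|$ missing $p$, and it meets each secant through $p$ twice. Hence it is a quadric surface, and $C$ is conic-connected.

Moreover $C$ is linearly normal. Otherwise it would be the projection of a manifold whose secant variety is a hypersurface of degree at least two, and the family of secants through $p$ would be reducible. Thus $h^0(\O_C(1))=2a$. The only such variety in the list (E) is $\p^1\times\p^r$. A Fano manifold of Picard number one with this variety of minimal rational tangents is $\G(1,r+2)$, by \cite{Mok}. It is dual defective only for $r$ even.

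\smallskip
{\it Case $k=1$.} We first show that $F$ is a complete intersection of $t'$ quadrics in its span. By (D), the base scheme of $Q_v$ is smooth. Its components other than $B$ miss $B$, so they have dimension less than $t$. Hence the section of $B$ by $t$ general hyperplanes is cut out by $Q_v$. By (D) it is a complete intersection of $t'$ quadrics. So $B\subseteq\p(\mathbf T_vF)$ is the complete intersection of $t'$ quadrics $G_i$. On $\mathbf T_vF$ we have $Q_v=\sum G_i\,y_i$, with $y_i\in E_v$ independent.

The second fundamental form of $F$ vanishes on $B$, so it is also spanned by the $G_i$. By (B), $F$ has codimension $t'$ in its span $\Lambda$, and the normal space of $F$ in $\Lambda$ injects into $E_v$. So $t'$ general quadrics through $C$ define $F$ in $\Lambda$ near $v$. As $F$ has index $r+1-t$, we have $c_1(N_{F/\Lambda})=2t'\psi$. The differentials of these quadrics are therefore independent along all of $F$. Their intersection in $\Lambda$ is connected, so it equals $F$.

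The $G_i$ have no linear syzygy. By \eqref{syz}, $\varphi(\mathbf T_vF)$ annihilates the $y_i$. For a general quadric singular at $v$ the map $\varphi$ is bijective, so $t'\leq w$.

Next we show that $w=1$. Put $M=r+w-t'$, and write $\Lambda=\p(U)$. The inclusion
\[N_{F/C}=\O^w\longrightarrow N_{F/\p(T)}=\O(1)^M\oplus\O(2)^{t'}\]
gives a bilinear map $\mu:\C^w\times U\to\C^M$. For $s\neq0$, the zero set of $\mu(s,\cdot)$ on $F$ has dimension less than $t'$, since the $t'$ quadratic components have no common zero on it.

Suppose that $s_1,s_2\in\C^w$ are independent. Consider the pairs $(z_1,z_2)\in U^2$ whose span lies in the cone over $F$ and which satisfy $\mu(s_1,z_1)+\mu(s_2,z_2)=0$. These are $3t'+M$ homogeneous equations, so the solutions have dimension at least $r-3w+2$. The dependent solutions have dimension at most $t'+1$, which is smaller. So some solution spans a line $l\subset F$. In the sequence
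\[0\to E^*|_l\to\O_l^M\oplus\O_l(-1)^{t'}\to\O_l(1)^w\to0,\]
the last map is then not onto on sections. Hence $H^1(\N(-1)|_l)\neq0$. This is impossible, since $\N$ is spanned.

Thus $w=1$ and $t'\leq1$. As $C$ is unirational, $W=\p^1$. If $t'=1$, then $\phi$ is a quadric fibration, and $C$ is a divisor of class $2\psi+jF$ in the $\p^r$-bundle of the spans of its fibers. The generic inclusion $\O(2\psi+jF)\to N_{C/\p(T)}$ gives a non-zero map $\N\to\O(-jF)$, so $j\leq0$. The Euler sequences give $c_r(N_{C/\p(T)})=4rd-4r^2+j$, so the self-intersection formula reads $(d-2r)^2=j$. Then $d=2r$, whereas $d$ is odd.

Hence $t'=0$, and $C$ is a scroll over $\p^1$. Now $c_r(N_{C/\p(T)})=(2r+1)d-r(r+1)$, so $(d-r)(d-r-1)=0$. Being non-degenerate in $\p^{2r}$, $C$ is the rational normal scroll $S(1,\ldots,1,2)$. This is the variety of minimal rational tangents of the symplectic or odd-symplectic Grassmannian of planes in $\C^{r+3}$. By \cite{HLi}, it characterizes that variety among Fano manifolds of Picard number one. So $X$ is a general hyperplane section of $\G(1,r+2)$, and again $r$ must be even. The last assertion of (2) follows from (D).

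\smallskip
Finally, let $k\geq3$. A general linear section of $X$ of codimension $k-2$ is prime Fano of defect two, with the same $r$. So $\p^1\times\p^r$ is a linear section of the variety of lines through a general point of $X$. That variety has secant defect at least $k$, hence $b_2=1$ by (A). This contradicts the Lefschetz Theorem.
\end{proof}

\begin{Corollary}\label{bound}
Let $X\subset\p^N$ be a non-linear manifold of dimension $n\geq10^5$ and dual defect $k>0$, which is not a scroll. Then $k\leq2$. Moreover:
\begin{enumerate}
\item $k=2$ if and only if $X$ is $\G(1,2m)$ in its Pl\"ucker embedding, or an isomorphic projection of it;
\item if $k=1$, then $X$ is either prime Fano or a fibration over a curve with general fiber $\G(1,2m)$.
\end{enumerate}
\end{Corollary}
\begin{proof}
Let $X\to W$ be the contraction of the contact lines. Its general fiber $X'$ is prime Fano, of dimension $n'=n-\dim W$ and defect $k'=k+\dim W$, by \cite{BFS}. It is not linear, since otherwise $X$ is a scroll by \cite{Ein}. By \cite{IR}, $k'\leq\frac{n'+2}3$. Hence $n'\geq\frac34n$ and $n'-k'\geq4\cdot10^4$. If $k'\geq2$, the theorem gives $k'=2$ and $X'\simeq\G(1,2m)$. If $k'=1$, then $X=X'$.
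\end{proof}

\begin{Remarks}
\begin{enumerate}
\item The bound in Corollary~\ref{bound} is attained in every dimension $4m-2$. Some lower bound on $n$ is needed, because of $S^{10}$ and its sections. We have not tried to optimize the constant.
\item Fano manifolds of bounded dimension form finitely many families, and the varieties in Theorem~\ref{main} are LQEL. So the conjecture of Ionescu and Russo holds, with at most finitely many families of exceptions, for $k\geq2$ and for quadratic manifolds of any positive defect.
\item For $k=1$, the hypothesis that $C$ is quadratic is essential to our proofs of Proposition~\ref{nontrivial} and of the case $k=1$ of Theorem~\ref{main}. Removing it would prove the conjecture in all large dimensions.
\end{enumerate}
\end{Remarks}

\begin{thebibliography}{BBFGK}
\bibitem[BBFGK]{BB} G. Barthel, J.-P. Brasselet, K.-H. Fieseler, O. Gabber, L. Kaup, Rel\`evement de cycles alg\'ebriques et homomorphismes associ\'es en homologie d'intersection, {\it Ann. of Math.} 141 (1995).
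\bibitem[BFS]{BFS} M. Beltrametti, M. L. Fania, A. J. Sommese, On the discriminant variety of a projective manifold, {\it Forum Math.} 4 (1992).
\bibitem[E]{Ein} L. Ein, Varieties with small dual varieties I, {\it Invent. Math.} 86 (1986); II, {\it Duke Math. J.} 52 (1985).
\bibitem[Fe]{Fe} T. Fedorov, On smooth projective varieties with positive duality defect, arXiv:2611.34498.
\bibitem[Fu]{Fu} W. Fulton, {\it Intersection Theory}, Springer, 1998.
\bibitem[FL]{FL} W. Fulton, R. Lazarsfeld, Connectivity and its applications in algebraic geometry, Lecture Notes in Math. 862, Springer, 1981.
\bibitem[HuL]{HL} D. Huybrechts, M. Lehn, {\it The Geometry of Moduli Spaces of Sheaves}, Cambridge, 2010.
\bibitem[HK]{HK} J.-M. Hwang, S. Kebekus, Geometry of chains of minimal rational curves, {\it J. Reine Angew. Math.} 584 (2005).
\bibitem[HwL]{HLi} J.-M. Hwang, Q. Li, Characterizing symplectic Grassmannians by varieties of minimal rational tangents, {\it J. Differential Geom.} 119 (2021).
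\bibitem[IL]{IL} B. Ilic, J. M. Landsberg, On symmetric degeneracy loci, spaces of symmetric matrices of constant rank and dual varieties, {\it Math. Ann.} 314 (1999).
\bibitem[IR1]{IR} P. Ionescu, F. Russo, On dual defective manifolds, arXiv:1209.2049.
\bibitem[IR2]{IR2} P. Ionescu, F. Russo, Conic-connected manifolds, {\it J. Reine Angew. Math.} 644 (2010).
\bibitem[IR3]{IR3} P. Ionescu, F. Russo, Manifolds covered by lines and the Hartshorne Conjecture for quadratic manifolds, {\it Amer. J. Math.} 135 (2013).
\bibitem[IR4]{IR4} P. Ionescu, F. Russo, Remarks on defective Fano manifolds, {\it Ann. Univ. Ferrara} 63 (2017).
\bibitem[L]{La} R. Lazarsfeld, {\it Positivity in Algebraic Geometry I, II}, Springer, 2004.
\bibitem[M]{Mok} N. Mok, Recognizing certain rational homogeneous manifolds of Picard number 1 from their varieties of minimal rational tangents, AMS/IP Stud. Adv. Math. 42, 2008.
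\bibitem[S]{So} A. J. Sommese, Submanifolds of abelian varieties, {\it Math. Ann.} 233 (1978).
\bibitem[W]{Wi} J. A. Wi\'sniewski, On a conjecture of Mukai, {\it Manuscripta Math.} 68 (1990).
\bibitem[Z]{Zak} F. L. Zak, {\it Tangents and Secants of Algebraic Varieties}, Amer. Math. Soc., 1993.
\end{thebibliography}

\end{document}
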